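\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\PP{\mathbb P}
\newcommand\Sph{\mathbb S}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\transp[1]{{#1}^{\top}}
\newcommand\abs[1]{\left|#1\right|}
\newcommand\norm[1]{\left\|#1\right\|}
\newcommand\defi[1]{\textbf{#1}}

\title{Simplicity of Lyapunov spectra for continued fraction algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Lyapunov exponents of a multidimensional continued fraction algorithm are pairwise distinct, unless the algorithm preserves a field of subspaces.
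More precisely, we show that there is always a largest such field, and that the quotient has a simple spectrum and a linear or symplectic monodromy group.
This holds in any dimension, for any algorithm that is convergent and expanding for an absolutely continuous ergodic probability, under integrability conditions. No Markov property is needed.
In particular, the spectrum is simple for the Brun and triangle algorithms in every dimension, and for every such algorithm that is unimodular and has a negative second exponent.
\end{abstract}

\tableofcontents

\section{Introduction}

A continued fraction algorithm on $n$ coordinates associates a sequence of matrices with a vector, and the growth of their products is described by Lyapunov exponents $\lambda_1 \geq \dots \geq \lambda_n$.
Lagarias showed in~\cite{Lagarias} that these exponents govern the quality of the approximations.
In this paper, we determine when the spectrum is simple, that is, when all these inequalities are strict.

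So far, this question has been treated one algorithm at a time.
Simplicity was proved by Broise-Alamichel and Guivarc'h for the Jacobi-Perron algorithm~\cite{BG}, by Avila and Viana for the Rauzy-Veech-Zorich induction on absolute homology~\cite{AV}, and by Herrera Torres for the Selmer algorithm~\cite{HT}.
In~\cite{FS}, Fougeron and Skripchenko treat the triangle and Cassaigne algorithms on three coordinates, by finding explicit matrices that satisfy the criterion of~\cite{MMY}.
They expect their method to work for any given simplex-splitting algorithm.
It requires a Markov partition, and a new computation for each algorithm and each dimension.

This article gives a general answer, in Theorem~\ref{thm:main}.
The only obstruction to simplicity is an invariant field of subspaces, and the spectrum is always simple on the quotient by the largest one.
The four results above are special cases.
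The theorem also covers the Brun and triangle algorithms in every dimension, for which we know no reference, and it applies to algorithms without a Markov partition.
The existence of the invariant measure is a hypothesis, and we prove nothing about the sign of $\lambda_2$.

The proof has two parts.
First, the attracting directions of the matrices of the algorithm are dense in an open set, which leaves only two possibilities for the group that they generate.
This argument on limit sets is due to Benoist~\cite{Benoist}.
Second, we follow the scheme of Furstenberg~\cite{Furstenberg} and Guivarc'h-Raugi~\cite{GR} for random matrices, with independence replaced by a density argument along cylinders.
Other simplicity criteria that avoid codings, in different settings, are due to Eskin-Matheus~\cite{EM} and Bader-Furman~\cite{BF}.

In Section~\ref{sec:settings}, we give the definitions and state the theorem.
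In Section~\ref{sec:ball}, we construct a ball on which many inverse branches are defined.
Then, in Section~\ref{sec:group}, we compute the group generated by these branches, and we prove the theorem in Section~\ref{sec:simple}.
Section~\ref{sec:criteria} gives three ways to find the largest invariant field.
We conclude in Section~\ref{sec:exs} with examples.

\section{Settings} \label{sec:settings}

\subsection{Continued fraction algorithms}

Let $n \geq 2$, and let $\Sph$ be the unit sphere of $\R^n$, with its distance $d$ and its Lebesgue measure $\sigma$.
A matrix $g \in \GL_n(\R)$ acts on $\Sph$ by $g \cdot x = gx/\abs{gx}$, with Jacobian $\abs{\det g}/\abs{gx}^n$.

A \defi{continued fraction algorithm} is given by the following data.
There is a finite set of \defi{states}, and each state $i$ carries an open set $X_i \subseteq \Sph$. We denote by $X$ their disjoint union.
There is a countable set of \defi{letters}, and each letter $a$ carries a source $i(a)$, a target $j(a)$, a matrix $A_a \in \GL_n(\R)$ and an open set $X_a \subseteq X_{i(a)}$ such that $A_a^{-1} \cdot X_a \subseteq X_{j(a)}$.
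The sets $X_a$ are disjoint and cover almost all of $X$.
For $x \in X_a$, we put
\[
    A(x) = A_a \quad \text{ and } \quad Tx = A_a^{-1} \cdot x \in X_{j(a)}.
\]
The algorithm is \defi{Markov} if $A_a^{-1} \cdot X_a = X_{j(a)}$ for every $a$.
For example, the matrices graphs of~\cite{Mercat} are Markov algorithms with finitely many letters.

For a word $w = a_1 \dots a_t$, we write $A_w = A_{a_1} \cdots A_{a_t}$.
The \defi{cylinder} $[w]$ is the set of $x$ such that $T^{s-1}x \in X_{a_s}$ for $1 \leq s \leq t$.
For $x \in [w]$ we write $A^t(x) = A_w$, so that $x = A^t(x) \cdot T^t x$.

\subsection{Lyapunov exponents}

In the whole paper, $\mu = h \sigma$ is an ergodic $T$-invariant probability on $X$.
We denote by $s_1(g) \geq s_2(g) \geq \dots$ the singular values of a linear map $g$.
We make the following hypotheses.
\begin{itemize}
    \item[(H1)] The functions $\log \norm{A}$ and $\log \norm{A^{-1}}$ are $\mu$-integrable.
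\end{itemize}
The \defi{Lyapunov exponents} $\lambda_k = \lim \frac1t \log s_k(A^t(x))$ then exist and are constant almost everywhere.
\begin{itemize}
    \item[(H2)] For $\mu$-almost every $x$, the diameter of the cylinder of length $t$ containing $x$ tends to $0$. Moreover, $\int \log \abs{A(x) Tx} \, d\mu(x) = \lambda_1 > \lambda_2$.
    \item[(H3)] Either the algorithm is Markov, or $\log \delta$ is $\mu$-integrable, where $\delta(x) = d(x, \Sph \backslash X_a)$ for $x \in X_a$.
\end{itemize}
Hypothesis (H2) says that the algorithm converges, and that all the exponents of the differential of $T$ are positive.
The next two lemmas give the usual ways to check (H2) and (H3).

\begin{lemma} \label{lem:positive}
    Assume (H1). Assume that the sets $X_i$ are contained in $\R_+^n$, that the matrices $A_a$ are non-negative, and that some word $u$ with $\mu([u]) > 0$ has a positive matrix. Then (H2) holds.
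\end{lemma}

\begin{proof}
    Almost every orbit visits $[u]$ with positive frequency.
    A non-negative invertible matrix does not expand the Hilbert metric of $\R_+^n$, and $A_u$ contracts it uniformly.
    Hence, for almost every $x$, the cone $A^t(x) \R_+^n$ has an angular diameter $O(e^{-ct})$, with $c > 0$.
    This cone contains the cylinder of $x$ and the columns of $A^t(x)$.
    Thus the cylinders shrink, and $\norm{\wedge^2 A^t(x)} = O(e^{-ct} \norm{A^t(x)}^2)$, which gives $\lambda_2 < \lambda_1$.
    When $T^t x \in [u]$, the coordinates of $T^t x$ are bounded below, so $\abs{A^t(x) T^t x}$ is comparable to $\norm{A^t(x)}$.
    As $\log \abs{A^t(x) T^t x}$ is a Birkhoff sum of $\log \abs{A(x) Tx}$, the integral in (H2) is $\lambda_1$.
\end{proof}

\begin{lemma}
    Assume that the sets $X_a$ are convex, that $\sum_a \sigma(X_a)^\gamma < \infty$ for some $\gamma \in (0,1)$, and that $h \in L^p(\sigma)$ for some $p > 1$. Then (H3) holds.
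\end{lemma}

\begin{proof}
    By convexity, $\sigma(X_a \cap \{\delta < \epsilon\}) \leq \min(\sigma(X_a), C\epsilon) \leq \sigma(X_a)^\gamma (C \epsilon)^{1-\gamma}$, where $C$ only depends on $n$.
    We sum over $a$ and use H\"older's inequality: $\mu(\delta < \epsilon)$ is bounded by a constant times a positive power of $\epsilon$.
\end{proof}

\subsection{Invariant fields of subspaces}

\begin{define}
    An \defi{invariant field} is a measurable map $x \mapsto W(x)$, taking countably many values among the subspaces of $\R^n$ other than $\R^n$, such that $W(x) = A(x) W(Tx)$ for $\mu$-almost every $x$.
    The algorithm is \defi{irreducible} if every invariant field is almost everywhere $\{0\}$.
\end{define}

If $W$ is an invariant field, then $\transp{A(x)}$ maps $W(x)^\perp$ onto $W(Tx)^\perp$.
This cocycle is dual to the one induced on $\R^n/W$, and we call its exponents the \defi{exponents of the quotient}.
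Our main result is the following.

\begin{thm} \label{thm:main}
    Assume (H1), (H2) and (H3).
    Then there is an invariant field $W$ that contains every other one almost everywhere, and the exponents of the quotient by $W$ are pairwise distinct.
    In particular, an irreducible algorithm satisfies
    \[
        \lambda_1 > \lambda_2 > \dots > \lambda_n.
    \]
\end{thm}

\begin{ex}
    The quotient cannot be avoided.
    The map $x \mapsto 2x \bmod 1$ on $(0,1)^{n-1}$ is a Markov algorithm with matrices $\left(\begin{smallmatrix} 2 & 0 \\ e & I \end{smallmatrix}\right)$, $e \in \{0,1\}^{n-1}$.
    Its exponents are $\log 2, 0, \dots, 0$, and $W$ is the hyperplane where the first coordinate vanishes.
\end{ex}

From now on, we assume (H1), (H2) and (H3).

\subsection{Natural extension}

The \defi{natural extension} is the set of sequences $\omega = (x_t)_{t \in \Z}$ with $Tx_t = x_{t+1}$.
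It carries the shift $\theta$ and an ergodic invariant probability $\hat\mu$ for which each $x_t$ has law $\mu$.
Let $a_t$ be the letter of $x_t$.
The \defi{past} of $\omega$ is $\pi = (a_t)_{t < 0}$, and we denote its law by $\mu^-$.
We write $w_t = a_{-t} \dots a_{-1}$ and $M_t = A_{w_t}$, so that $M_t \cdot x_0 = x_{-t}$.

\begin{lemma} \label{lem:E}
    Let $\kappa = (\lambda_1 - \lambda_2)/2$. For almost every $\omega$, there are a hyperplane $E(\omega)$ not containing $x_0$ and a constant $C$ such that
    \[
        \forall t \geq 0,\ \forall u \in E(\omega), \quad \abs{M_t u} \leq C e^{-\kappa t} \abs{M_t x_0} \abs{u}.
    \]
    Moreover, every invariant field satisfies $W(x_0) \subseteq E(\omega)$ almost everywhere.
\end{lemma}

\begin{proof}
    The sequence $M_t$ is a cocycle over $\theta^{-1}$ with exponents $\lambda_k$, and $\frac1t \log \abs{M_t x_0} \to \lambda_1$ by (H2).
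    We take for $E(\omega)$ the hyperplane of vectors with exponent at most $\lambda_2$, given by Oseledets' theorem.

    Let $W$ be an invariant field. A countable union of proper subspaces is negligible, so the distance from $x$ to $W(x)$ is almost everywhere positive.
    If $W(x_0)$ contains a vector $x_0 + u$ with $u \in E(\omega)$, then the distance from $x_{-t}$ to $W(x_{-t}) = M_t W(x_0)$ tends to $0$.
    By Poincar\'e recurrence, this has probability zero.
\end{proof}

\section{Construction of a ball with many inverse branches} \label{sec:ball}

In this section, we construct the substitute for a Markov partition.
By a ball we mean a closed ball of radius less than a right angle, contained in some $X_i$.
A word $w$ is a \defi{branch} on a ball $B \subseteq X_i$ if its last letter has target $i$ and if $A_w \cdot B \subseteq [w]$.
In this case, $A_w \cdot B$ is the set of points of $[w]$ that $T^{\abs{w}}$ sends to $B$.

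\subsection{Good times}

For a ball $B$ and an integer $K \geq 1$, let $P$ be the set of pasts such that, for every $t \geq 1$,
\begin{itemize}
    \item[(a)] $w_t$ is a branch on $B$,
    \item[(b)] the diameter of $M_t \cdot B$ is at most $K e^{-\kappa t}$,
    \item[(c)] $\abs{M_t z} \leq K \abs{M_t z'}$ for all $z, z' \in B$,
    \item[(d)] $\mu(M_t \cdot B) \geq \mu([w_t])/K$.
\end{itemize}
This set is closed in the product topology. Let $G = \{\omega \mid \pi \in P,\ x_0 \in B\}$.

\begin{lemma}
    We can choose $B$ and $K$ such that $\hat\mu(G) > 0$.
\end{lemma}

\begin{proof}
    We fix a countable family of balls whose interiors form a basis of $X$, and we show that almost every $\omega$ belongs to $G$ for some $B$ in this family and some $K$.

    A point $z$ at distance at most $r$ from $x_0$ is of the form $c x_0 + u$, with $u \in E(\omega)$ and $\abs{c-1} + \abs{u} = O(r)$.
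    For $r$ small enough, Lemma~\ref{lem:E} gives, for every $t \geq 0$,
    \[
        \tfrac12 \leq \abs{M_t z}/\abs{M_t x_0} \leq 2 \quad \text{ and } \quad d(M_t \cdot z, x_{-t}) \leq C'(\omega) r e^{-\kappa t}.
    \]
    So every small ball containing $x_0$ satisfies (b) and (c) for $K$ large.
    If the algorithm is Markov, it also satisfies (a).
    Otherwise, (H3) and the ergodic theorem give $\delta(x_{-t}) \geq c(\omega) e^{-\kappa t}$ for every $t \geq 1$, with $c(\omega) > 0$, and (a) holds as soon as $C'(\omega) r < c(\omega)$.

    When (a) holds, $\mu(M_t \cdot B)/\mu([w_t])$ is the conditional probability of the event $x_0 \in B$ given $w_t$.
    These conditional probabilities form a martingale.
    Almost everywhere on the event $x_0 \in B$, its terms and its limit are positive, so its infimum is positive. This gives (d).
\end{proof}

We fix such $B$ and $K$.
We say that $t \geq 1$ is a \defi{good time} for $\omega$ if $\theta^t \omega \in G$.
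Almost every $\omega$ has infinitely many good times.
At a good time, the word $w = a_0 \dots a_{t-1}$ satisfies (a)--(d), and $x_0 \in A_w \cdot B$.
By (c) and the formula for the Jacobian, every measurable set $D \subseteq B$ satisfies
\begin{equation} \label{eq:distortion}
    K^{-n} \frac{\sigma(D)}{\sigma(B)} \leq \frac{\sigma(A_w \cdot D)}{\sigma(A_w \cdot B)} \leq K^n \frac{\sigma(D)}{\sigma(B)}.
\end{equation}

\subsection{Density along cylinders}

\begin{prop} \label{prop:density}
    The following holds.
    \begin{enumerate}
        \item The measures $\mu$ and $\sigma$ are equivalent on $B$.
        \item Let $\phi$ be a measurable map from $B$ to a separable metric space.
        For almost every $\omega$ with $x_0 \in B$, the maps $z \mapsto \phi(A^t(x_0) \cdot z)$ converge in $\sigma$-measure on $B$ to the constant $\phi(x_0)$, as $t \to \infty$ along good times.
        \item On $P \times B$, the law of $(\pi, x_0)$ is at most $K^n \sigma(B)^{-1} \mu^- \otimes \sigma$.
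    \end{enumerate}
\end{prop}

\begin{proof}
    Let $N$ be the set of points whose cylinders shrink. By (H2), $h$ vanishes almost everywhere outside $N$.
    The set $N$ belongs to the $\sigma$-algebra generated by cylinders.
    So does $N \cap O$ for $O$ open, since a point of $N$ is in $O$ if and only if one of its cylinders is contained in $O$.
    Hence, so does every Borel subset of $N$.
    Let $h_t$ be the function obtained by averaging $h$ on each cylinder of length $t$.
    By the martingale theorem, $h_t \to h$ in $L^1(\sigma)$.
    By the same theorem, $\mu$-almost every point of a given measurable set is a density point of it along its cylinders, and $\mu$-almost every $x_0$ satisfies $\int_{[w]} \abs{h - h(x_0)} d\sigma = o(\sigma([w]))$, where $w = a_0 \dots a_{t-1}$.

    We have $h(x_0) > 0$ almost surely. At good times, (d) then reads
    \[
        h(x_0) \sigma(A_w \cdot B) \geq h(x_0) \sigma([w])/K - o(\sigma([w])),
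    \]
    so $\sigma(A_w \cdot B) \geq \sigma([w])/(2K)$ for $t$ large.
    With~\eqref{eq:distortion}, we deduce that if $x_0$ is a density point of a set $Y$, then
    \begin{equation} \label{eq:blowup}
        \sigma(\{z \in B \mid A_w \cdot z \notin Y\}) \to 0 \quad \text{ along good times.}
    \end{equation}

    Take $Y = \{h > 0\}$. As $\mu$ is invariant, the iterates of $T$ send $\sigma$-almost every point of $Y$ to $Y$.
    So~\eqref{eq:blowup} gives $\sigma(B \backslash Y) = 0$, which is the first point.
    For the second point, we cover the metric space by countably many Borel sets of diameter less than $\epsilon$, and we apply~\eqref{eq:blowup} to their preimages under $\phi$.

    For the third point, let $F \subseteq P$ be closed and $D \subseteq B$ be measurable.
    Let $F_t$ be the set of words $w_t$ of the elements of $F$. Since $A_w \cdot B \subseteq [w]$ for $w \in F_t$, inequality~\eqref{eq:distortion} gives
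    \[
        \hat\mu(\pi \in F,\ x_0 \in D) \leq \sum_{w \in F_t} \mu(A_w \cdot D)
        \leq K^n \frac{\sigma(D)}{\sigma(B)} \sum_{w \in F_t} \mu([w]) + \norm{h - h_t}_1.
    \]
    As $F$ is closed, the last sum tends to $\mu^-(F)$.
    The inequality extends to every Borel set $F$ by regularity, and then from rectangles to all measurable sets.
\end{proof}

\section{Computation of the monodromy group} \label{sec:group}

Let $S$ be the set of matrices $A_w$, where $w$ is a branch on $B$ such that $A_w \cdot B$ is contained in the interior of $B$, in the same state.
It is a semigroup.
The \defi{monodromy group} $\Gamma$ is the countable group generated by $S$.
We denote by $H$ the Zariski closure of $S$ in $\GL_n(\C)$. It is a group, and we denote its identity component by $H^0$.

A matrix is \defi{proximal} if it has a simple eigenvalue of modulus larger than all the others.
The corresponding eigenline is its \defi{attracting line}.
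An element $g$ of $S$ maps the convex cone over $B$ into its interior.
By the Perron-Frobenius theorem, $g$ is proximal, and its attracting line meets $g \cdot B$.

\begin{lemma} \label{lem:S}
    For almost every $\omega$ with $x_0 \in B$, we have $A^t(x_0) \in S$ for every large good time $t$, and $A^t(x_0) \in \Gamma$ for every $t$ such that $x_t \in B$.
    The attracting lines of the elements of $S$ are dense in $B$.
\end{lemma}

\begin{proof}
    Along good times, $A^t(x_0) \cdot B$ shrinks to $x_0$, which is almost surely interior to $B$.
    This gives the first claim, and also the last one since $\mu$ has full support in $B$.
    If $x_t \in B$ and if $u$ is a large good time, then $A^t(x_0) = A^u(x_0) A^{u-t}(x_t)^{-1}$ is a quotient of two elements of $S$.
\end{proof}

\subsection{The largest invariant field}

Let $\Psi$ be a measurable map from $B$ to a set on which $\Gamma$ acts.
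We say that $\Psi$ is \defi{equivariant} if, for almost every $x \in B$, we have $\Psi(x) = A^t(x) \Psi(T^t x)$ whenever $T^t x \in B$.
This implies
\begin{equation} \label{eq:equivariant}
    \Psi(g \cdot z) = g \Psi(z) \quad \text{ for every $g \in S$ and almost every $z \in B$.}
\end{equation}

\begin{lemma} \label{lem:constant}
    An equivariant map that takes countably many values is almost everywhere constant, and its value is fixed by $\Gamma$.
\end{lemma}

\begin{proof}
    We apply Proposition~\ref{prop:density} with the discrete metric.
    By~\eqref{eq:equivariant}, $\Psi$ takes the value $A^t(x_0)^{-1} \Psi(x_0)$ outside a subset of $B$ whose measure tends to $0$ along good times.
    So $\Psi$ is constant, and~\eqref{eq:equivariant} shows that its value is fixed by $S$.
\end{proof}

\begin{prop} \label{prop:W}
    There is a largest proper $H^0$-invariant subspace of $\C^n$.
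    It is the complexification of a $\Gamma$-invariant subspace $W_0$ of $\R^n$, which is defined over $\Q$ if the matrices $A_a$ are rational.
    There is a largest invariant field $W$, and $W(x) = W_0$ for almost every $x \in B$.
\end{prop}

\begin{proof}
    Let $W_1$ and $W_2$ be proper $H^0$-invariant subspaces.
    By Lemma~\ref{lem:S}, there is $g \in S$ whose attracting line is not in $W_1 \cup W_2$. Replacing $g$ by a power, we can assume that $g \in H^0$.
    A $g$-invariant subspace that does not contain the attracting line lies in the complementary $g$-invariant hyperplane.
    Hence $W_1 + W_2$ is proper, and there is a largest such subspace.
    Being unique, it is stable under $H$, which normalizes $H^0$, and under every automorphism of $\C$ that fixes the entries of the matrices $A_a$.
    This gives the claims on $W_0$.

    For almost every $x$, let $t \geq 0$ be the first time such that $T^t x \in B$, and let $W(x) = A^t(x) W_0$.
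    By Lemma~\ref{lem:S}, this is an invariant field.
    By Lemma~\ref{lem:constant}, any other invariant field is almost everywhere equal on $B$ to a proper $\Gamma$-invariant subspace, which is contained in $W_0$.
    By invariance, it is contained in $W$ almost everywhere on $X$.
\end{proof}

\subsection{The group on the quotient}

Let $V = \R^n / W_0$ and $r = \dim V$.
If $r = 1$, then Theorem~\ref{thm:main} is proved, so we assume $r \geq 2$.
We write $\bar g$ for the map induced by $g$ on $V$.
We use the following classical result (see~\cite{Onishchik}): a connected semisimple subgroup of $\SL_r(\C)$ that acts transitively on $\PP(\C^r)$ is either $\SL_r(\C)$ or the group of a symplectic form.

\begin{prop} \label{prop:group}
    One of the following holds.
    \begin{itemize}
        \item \defi{Linear case}: the image of $H^0$ contains $\SL(V)$.
        \item \defi{Symplectic case}: the image of $H^0$ contains $\Sp(V,\beta)$ for some real symplectic form $\beta$, and $\Gamma$ preserves $\beta$ up to scalars.
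    \end{itemize}
\end{prop}

\begin{proof}
    By maximality of $W_0$, the group $H^0$ acts irreducibly on $V_\C$.
    Let $O$ be a closed orbit of $H^0$ in $\PP(V_\C)$, for instance an orbit of minimal dimension. By irreducibility, $O$ spans $V_\C$.

    Let $g \in S$ have its attracting line outside $W_0$. Then $\bar g$ is proximal, and we can assume that $g \in H^0$.
    Some point of $O$ is outside the $\bar g$-invariant hyperplane complementary to the attracting line, and its iterates under $\bar g$ converge to this line.
    So the attracting line of $\bar g$ belongs to $O$.
    By Lemma~\ref{lem:S}, these lines are dense in a non-empty open subset of $\PP(V)$.
    Since $O$ is Zariski closed, we get $O = \PP(V_\C)$.

    The image of $H^0$ is connected and irreducible, so it is the product of a group of scalars and of its derived group, which is semisimple.
    This derived group acts transitively on $\PP(V_\C)$, hence it is linear or symplectic.
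    In the second case, its invariant form is unique up to a scalar.
    The derived group is stable under complex conjugation and is normalized by $\Gamma$.
    Thus the form can be chosen real, and $\Gamma$ preserves it up to scalars.
\end{proof}

\section{Simplicity of the spectrum} \label{sec:simple}

Let $\chi_1 \geq \dots \geq \chi_r$ be the exponents of the quotient by $W$.
In this section, we prove that $\chi_k > \chi_{k+1}$ for $1 \leq k < r$ in the linear case, and for $1 \leq k \leq r/2$ in the symplectic case.
This is enough for Theorem~\ref{thm:main}. Indeed, in the symplectic case, $\chi_k + \chi_{r+1-k}$ does not depend on $k$, since $\bar A^t(x)$ is a symplectic similitude at each return to $B$.

We fix such an integer $k$.
We identify $V$ with $W_0^\perp$, so that $\transp{\bar g}$ is the restriction of $\transp{g}$.
For a $k$-plane $F$ of $V$, let $v_F \in \wedge^k V$ be a unit vector representing it.

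\subsection{An irreducible representation}

Let $U = \wedge^k V$ in the linear case.
In the symplectic case, let $U$ be the span of the vectors $v_F$ with $F$ isotropic.
The group $\Gamma$ preserves $U$, and we write $g_U$ for the action of $g$ on $U$.

\begin{lemma} \label{lem:U}
    The following holds.
    \begin{enumerate}
        \item No finite union of proper non-zero subspaces of $U$ is $S$-invariant, and $p_U$ is proximal for some $p \in S$.
        \item For $g \in \Gamma$, up to bounded factors, $\norm{g_U}$ is equal to $\norm{\wedge^k \bar g}$, and $s_2(g_U)/s_1(g_U)$ is equal to $s_{k+1}(\bar g)/s_k(\bar g)$.
        \item No vector $v_F$ is orthogonal to $U$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    The space $U$ is a fundamental representation of the connected group $\SL(V)$ or $\Sp(V,\beta)$. It is absolutely irreducible, and generic diagonal elements are proximal on it.
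    By a theorem of Goldsheid and Margulis (see~\cite{GM} and~\cite[Chapter~6]{BQ}), an irreducible semigroup of real matrices contains a proximal element as soon as the real points of its Zariski closure do.
    With Proposition~\ref{prop:group}, this gives the first point.

    The other points are clear in the linear case.
    In the symplectic case, let $e_1, \dots, e_r$ be a symplectic basis, where $e_i$ is paired with $e_{r+1-i}$.
    By the Cartan decomposition, it is enough to prove the second point for a diagonal similitude with non-increasing positive entries.
    Its two largest eigenvalues on $\wedge^k V$ are attained at $e_1 \wedge \dots \wedge e_k$ and $e_1 \wedge \dots \wedge e_{k-1} \wedge e_{k+1}$, which both belong to $U$.

    For the third point, we need an isotropic $k$-plane complementary to $F^\perp$.
    Take a subspace $N \subseteq F^\perp$ of dimension $r/2$, and a Lagrangian subspace $L$ complementary to $N$.
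    Then $L + F^\perp = V$, so $L$ contains a suitable $k$-plane.
    To see that $L$ exists, write $q = r/2$ and choose a symplectic basis $(e_i, f_i)_{i \leq q}$ such that $N$ is spanned by $e_1, \dots, e_{q-l}$ and $f_1, \dots, f_l$, with $2l \leq q$.
    We can take for $L$ the span of $f_{l+1}, \dots, f_{q-l}$ and of the vectors $e_i + e_{q+1-i}$ and $f_i - f_{q+1-i}$, for $i \leq l$.
\end{proof}

\subsection{Equivariant measures}

\begin{lemma} \label{lem:exist}
    Let $R$ be a measure preserving map of a standard probability space, and let $Y$ be a compact metric space.
    Let $g(x)$ be homeomorphisms of $Y$, and let $Y_x$ be non-empty closed subsets of $Y$, with $g(x) Y_{Rx} = Y_x$.
    Assume that both depend measurably on $x$ and take countably many values.
    Then there is a measurable family of probabilities $m_x$ on $Y_x$ such that $m_x = g(x) m_{Rx}$ almost everywhere.
\end{lemma}

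\begin{proof}
    The measurable families of probabilities on the sets $Y_x$ form a non-empty convex weak-$*$ compact subset of the dual of $L^1(C(Y))$.
    The affine map $(m_x) \mapsto (g(x) m_{Rx})$ preserves this set.
    It is weak-$*$ continuous, being the adjoint of the map that sends $\phi$ to the conditional expectation of $\phi(x) \circ g(x)$ given $Rx$.
    So it has a fixed point, by the Markov-Kakutani theorem.
\end{proof}

We apply this lemma to the first return map of $T$ on $B$, with $Y_x = Y = \PP(U)$.
We get an equivariant family $(m_x)_{x \in B}$ of probabilities on $\PP(U)$.
Let $\nu = \sigma(B)^{-1} \int_B m_z \, d\sigma(z)$.
For a subspace $L$ of $U$, we write $\nu(L)$ instead of $\nu(\PP(L))$.

\begin{lemma} \label{lem:proper}
    We have $\nu(L) = 0$ for every proper subspace $L$ of $U$.
\end{lemma}

\begin{proof}
    Otherwise, consider the proper subspaces with $\nu(L) > 0$ of minimal dimension.
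    Their pairwise intersections are $\nu$-negligible, so there are countably many of them.
    Let $\mathcal L$ be the countable set of their images under $\Gamma$.
    For almost every $x$, we have $\sum_{L \in \mathcal L} m_x(L) \leq 1$.
    Hence $f(x) = \max_{L \in \mathcal L} m_x(L)$ exists.
    This function is invariant under the first return map, which is ergodic, so it is a positive constant.
    The set $\Psi(x)$ of elements of $\mathcal L$ attaining the maximum is finite and non-empty, and $\Psi$ is equivariant.
    By Lemma~\ref{lem:constant}, $\Gamma$ preserves a finite set of proper non-zero subspaces, in contradiction with Lemma~\ref{lem:U}.
\end{proof}

\begin{prop} \label{prop:contraction}
    For almost every $x \in B$, the measure $m_x$ is the Dirac mass at a line $\xi(x)$.
    For almost every $\omega$ with $x_0 \in B$, every limit point of $A^t(x_0)_U / \norm{A^t(x_0)_U}$ along good times has image $\xi(x_0)$.
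\end{prop}

\begin{proof}
    Let $\omega$ satisfy Lemma~\ref{lem:S} and Proposition~\ref{prop:density} for the map $x \mapsto m_x$.
    Let $Q \neq 0$ be such a limit point, obtained from matrices $g_j = A^{t_j}(x_0) \in S$.
    By~\eqref{eq:equivariant}, and after extraction, we have $g_j m_z = m_{g_j \cdot z} \to m_{x_0}$ for almost every $z \in B$.
    By Lemma~\ref{lem:proper}, $m_z(\ker Q) = 0$ for almost every $z$, and then $g_j m_z \to Q m_z$.
    So $Q m_z = m_{x_0}$ for almost every $z \in B$.
    We can replace $z$ by $g \cdot z$ with $g \in S$. Integrating in $z$, we get
    \[
        Q \nu = m_{x_0} \quad \text{ and } \quad Q g_U \nu = m_{x_0} \text{ for every } g \in S.
    \]

    Let $p \in S$ be proximal on $U$. The sequence $p_U^{2j}/\norm{p_U^{2j}}$ converges to a map $\Pi$ of rank one.
    By irreducibility, there is $g \in S$ such that $Q g_U \Pi \neq 0$.
    As $\nu(\ker \Pi) = 0$, the measures $Q g_U p_U^{2j} \nu$ converge to the Dirac mass at the image of $Q g_U \Pi$.
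    They are all equal to $m_{x_0}$, so $m_{x_0}$ is the Dirac mass at a line $\xi(x_0)$.
    Finally, $Q \nu = m_{x_0}$ means that $\nu(Q^{-1} \xi(x_0)) = 1$.
    By Lemma~\ref{lem:proper}, $Q^{-1} \xi(x_0) = U$.
\end{proof}

\subsection{The gap between two consecutive exponents}

Let $L$ be an isomorphism between two Euclidean spaces $E$ and $E'$, and let $F$ be a $k$-plane of $E$. We define
\[
    \Delta(L,F) = \norm{L : E/F \to E'/LF} \, \norm{(L|_F)^{-1}}.
\]
It satisfies $\Delta(L'L,F) \leq \Delta(L',LF) \Delta(L,F)$.
The first factor is at most $\norm{\wedge^{k+1} L}/\abs{\wedge^k L \, v_F}$, and the second one is at most $\norm{\wedge^{k-1} L}/\abs{\wedge^k L \, v_F}$. Thus
\begin{equation} \label{eq:Delta}
    \Delta(L,F) \leq \frac{s_{k+1}(L)}{s_k(L)} \left( \frac{\norm{\wedge^k L}}{\abs{\wedge^k L \, v_F}} \right)^2.
\end{equation}

We now construct $k$-planes that are transverse to $\xi$.
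The pair $(\pi, W(x_0))$ of $\theta^{-1} \omega$ is a function of the same pair for $\omega$, since $W(x_{-1}) = A_{a_{-1}} W(x_0)$.
We apply Lemma~\ref{lem:exist} on the space of these pairs, with the matrices $\transp{A}_{a_{-1}}$ acting on the Grassmannian of $k$-planes.
We get probabilities $\eta_\omega$ on the set of $k$-planes of $W(x_0)^\perp$, which only depend on $(\pi, W(x_0))$, and such that $\eta_{\theta \omega} = \transp{A(x_0)} \eta_\omega$.
The probability $\Lambda = \int \delta_\omega \otimes \eta_\omega \, d\hat\mu(\omega)$ is then invariant under
\[
    \Phi(\omega, F) = (\theta \omega, \transp{A(x_0)} F).
\]

\begin{lemma} \label{lem:transverse}
    For $\Lambda$-almost every $(\omega,F)$ with $\omega \in G$, the vector $v_F$ is not orthogonal to $\xi(x_0)$.
\end{lemma}

\begin{proof}
    On $G$ we have $W(x_0) = W_0$, so $\eta_\omega$ is a function $\eta_\pi$ of the past alone.
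    By the third point of Proposition~\ref{prop:density}, the measure of the bad set is at most
    \[
        K^n \int_P \int \frac{\sigma(\{z \in B \mid v_F \perp \xi(z)\})}{\sigma(B)} \, d\eta_\pi(F) \, d\mu^-(\pi).
    \]
    The integrand is $\nu(U \cap v_F^\perp)$. It is zero by Lemmas~\ref{lem:U} and~\ref{lem:proper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Let $L_t$ be the restriction of $\transp{A^t(x_0)}$ to $W(x_0)^\perp$.
    Take a $\Lambda$-typical pair $(\omega,F)$ with $\omega \in G$, and let $t \to \infty$ along good times.
    The limit points $Q$ of Proposition~\ref{prop:contraction} have rank one, so $s_{k+1}(L_t)/s_k(L_t) \to 0$ by Lemma~\ref{lem:U}.
    By Lemma~\ref{lem:transverse}, $v_F$ is not orthogonal to their image, so $\abs{\wedge^k L_t \, v_F}/\norm{\wedge^k L_t}$ stays bounded below.
    Hence~\eqref{eq:Delta} gives $\Delta(L_t,F) \to 0$.

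    Therefore, for some integer $N$, the set
    \[
        Z = \{(\omega,F) \mid \omega \in G \text{ and } \Delta(L_t,F) \leq 1/2 \text{ for every good time } t \geq N\}
    \]
    has positive measure.
    Let $\Lambda'$ be an ergodic component of $\Lambda$ that projects on $\hat\mu$ and satisfies $\Lambda'(Z) > 0$.
    Let $0 = t_0 < t_1 < \dots$ be the times at which the $\Phi$-orbit of a $\Lambda'$-typical point of $Z$ is in $Z$.
    For each $j$, the integer $t_{(j+1)N} - t_{jN}$ is at least $N$, and it is a good time for $\theta^{t_{jN}} \omega$.
    By submultiplicativity, $\Delta(L_{t_{jN}},F) \leq 2^{-j}$.
    Since $t_{jN}/j \to N/\Lambda'(Z)$, we obtain
    \[
        \lim_{t \to \infty} \frac1t \log \Delta(L_t,F) < 0.
    \]
    This limit is the largest exponent of the cocycle on $W^\perp/F$, minus its smallest exponent on $F$.
    The cocycle is block triangular, so its $k$ exponents on $F$ and its $r-k$ exponents on $W^\perp/F$ form the list $\chi_1, \dots, \chi_r$.
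    The former are all larger than the latter, hence $\chi_k > \chi_{k+1}$.
\end{proof}

\section{Computation of the largest invariant field} \label{sec:criteria}

In this section, we give three ways to determine $W$.
The first one needs no Markov property and no information on the matrices, except that they are unimodular.

\begin{prop} \label{prop:pisot}
    Assume that the matrices $A_a$ are in $\GL_n(\Z)$ and that $\lambda_2 < 0$.
    Then the algorithm is irreducible, and its spectrum is simple.
\end{prop}

\begin{proof}
    Take a typical $\omega$ with $x_0 \in B \backslash W_0$, a large good time $t$, and $g = A^t(x_0) \in S$.
    The attracting point $z \in B$ of $g$ is close to $x_0$, so it is not in $W_0$.
    By (c) and (H2), its eigenvalue is $\abs{gz} \geq \abs{g x_t}/K = e^{(\lambda_1 + o(1))t}$.
    The other eigenvalues have modulus at most $\norm{\wedge^2 g}/\abs{gz} \leq e^{(\lambda_2 + o(1))t} < 1$.
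    So all the eigenvalues of $g$ on $W_0$ have modulus less than $1$.
    But $W_0$ is rational by Proposition~\ref{prop:W}, so the determinant of $g$ on $W_0$ is $\pm 1$. Hence $W_0 = \{0\}$.
\end{proof}

For a Markov algorithm, a \defi{loop} is a word that labels a closed path in the graph whose vertices are the states and whose edges are the letters.

\begin{prop} \label{prop:loops}
    Assume that the algorithm is Markov and that $\mu(X_i) > 0$ for every state $i$.
    Then $\Gamma$ is generated by the matrices of the loops at the state of $B$.
    If the matrices are rational, and if the characteristic polynomial of some loop is irreducible over $\Q$, then the algorithm is irreducible.
\end{prop}

\begin{proof}
    The elements of $S$ come from loops at the state of $B$.
    By (H2) and Lemma~\ref{lem:S}, there is such a loop $u$ whose cylinder is contained in the interior of $B$.
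    If $v$ is any loop at this state, then $A_u$ and $A_u A_v$ are in $S$, so $A_v \in \Gamma$.

    By ergodicity, the graph is strongly connected.
    So any loop $v$ can be completed to a loop $pvq$ at the state of $B$, and then $A_p A_v A_p^{-1} = A_{pvq} A_{pq}^{-1} \in \Gamma$.
    This matrix preserves the proper rational subspace $W_0$.
    If its characteristic polynomial is irreducible, then $W_0 = \{0\}$.
\end{proof}

The last criterion uses the dual coordinate of the natural extension.

\begin{prop} \label{prop:dual}
    Under the hypotheses of Lemma~\ref{lem:positive}, for almost every $\omega$, the intersection $\bigcap_t \transp{M}_t \R_+^n$ is a half line $\R_+ y(\omega)$, and $W(x_0) \subseteq y(\omega)^\perp$.
\end{prop}

\begin{proof}
    As in Lemma~\ref{lem:positive}, these nested cones have an angular diameter $O(e^{-ct})$, and they contain the rows of $M_t$.
    So every $u \in y(\omega)^\perp$ satisfies $\abs{M_t u} = O(e^{-ct} \norm{M_t})$.
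    Hence $y(\omega)^\perp = E(\omega)$, and we conclude by Lemma~\ref{lem:E}.
\end{proof}

\section{Examples} \label{sec:exs}

We now go through classical algorithms, with any number $n = m+1 \geq 3$ of coordinates.
In the first four examples, the algorithm is Markov with non-negative matrices, and $\mu$ is equivalent to $\sigma$.
So (H3) holds, and Lemma~\ref{lem:positive} gives (H2) as soon as some loop has a primitive matrix.
We recall Perron's criterion: an integer polynomial $\tau^n + c_{n-1} \tau^{n-1} + \dots + c_0$ with $c_0 \neq 0$ is irreducible if $\abs{c_{n-1}} > 1 + \abs{c_{n-2}} + \dots + \abs{c_0}$.

\subsection{Brun}

This algorithm acts on the cone $x_0 > \dots > x_m > 0$. It replaces $x_0$ by $x_0 - x_1$ and sorts the result.
It is Markov with one state, and it has an ergodic invariant probability equivalent to $\sigma$ (see~\cite{AN,Schweiger}).
Its $n$ matrices are $(I + E_{0,1}) P_j$, for $0 \leq j \leq m$, where $E_{0,1}$ is an elementary matrix and $P_j$ permutes cyclically the first $j+1$ coordinates.
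The last one is primitive.
They generate $\GL_n(\Z)$, so $\Gamma = \GL_n(\Z)$ by Proposition~\ref{prop:loops}, and $W_0 = \{0\}$.
Thus \emph{the spectrum of the Brun algorithm is simple in every dimension}.

\subsection{Triangle}

The triangle algorithm acts on the same cone by
\[
    (x_0, \dots, x_m) \mapsto (x_1, \dots, x_m, x_0 - x_1 - b x_m), \qquad b = \left\lfloor \frac{x_0 - x_1}{x_m} \right\rfloor.
\]
It is Markov with one state.
Garrity and Lehmann Duke proved in~\cite{GLD} that it is ergodic, with invariant density $1/(x_1 \cdots x_{m-1} (1 + x_m))$ in the chart $x_0 = 1$.
The law of $x_m$ has a density $O(\abs{\log x_m}^{m-1})$ and $b \leq 1/x_m$, so the measure is finite and (H1) holds.
The matrix of the letter $b$ is primitive, with characteristic polynomial $\tau^n - \tau^{n-1} - b\tau - 1$.
For $b = 4$, the reciprocal polynomial satisfies Perron's criterion.
By Proposition~\ref{prop:loops}, \emph{the spectrum of the triangle algorithm is simple in every dimension}.
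The case $n = 3$ is in~\cite{FS}.

\subsection{Selmer}

This algorithm replaces $x_0$ by $x_0 - x_m$ and sorts the result.
On the absorbing cone where $x_{m-1} + x_m > x_0$, it is Markov with one state and two letters, and it has an ergodic invariant probability equivalent to $\sigma$ (see~\cite{Schweiger}).
One of the two matrices is primitive, with characteristic polynomial $\tau^n - \tau - 1$, which is irreducible by~\cite{Selmer}.
We recover the result of~\cite{HT}.

\subsection{Jacobi-Perron}

This algorithm acts on $(0,1)^m$ by $\alpha \mapsto (\{\alpha_2/\alpha_1\}, \dots, \{\alpha_m/\alpha_1\}, \{1/\alpha_1\})$.
It is Markov if we take as states the $m!$ possible orders of the coordinates.
See~\cite{Lagarias,Schweiger} for the invariant measure and for (H1).
The digit $(0, \dots, 0, 3)$ gives a loop with a primitive matrix, whose characteristic polynomial $\tau^n - 3\tau^{n-1} - 1$ satisfies Perron's criterion.
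We recover the simplicity theorem of~\cite{BG}.

\subsection{Matrices graphs with domains of positive measure}

Consider a matrices graph with non-negative matrices.
Following~\cite{Mercat}, its \defi{domains} are cones $D_i \subseteq \R_+^n$ such that each $D_j$ is, up to a negligible set, the disjoint union of the cones $\transp{A}_a D_{i(a)}$ over the letters $a$ with target $j$.
The map $(x,y) \mapsto (A(x)^{-1} \cdot x, \transp{A(x)} \cdot y)$ is then almost everywhere a bijection of $\bigcup_i X_i \times (D_i \cap \Sph)$, and it preserves the measure $d\sigma(x) d\sigma(y)/(x|y)^n$ (see~\cite{AN,Mercat}).

Assume that this measure is finite and non-zero, that its normalized projection $\mu$ is ergodic, and that some word of positive measure has a positive matrix.
The second coordinate is the direction $y(\omega)$ of Proposition~\ref{prop:dual}.
Its law is absolutely continuous, so it gives no mass to a countable union of hyperplanes.
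Hence $W = \{0\}$, and the spectrum is simple.

\subsection{Rauzy-Veech-Zorich}

This example shows the role of the quotient.
The Zorich acceleration of the Rauzy-Veech induction is a Markov algorithm, whose states are the pairs formed by a permutation and the type of the next step.
It satisfies (H1) and the hypotheses of Lemma~\ref{lem:positive}, see~\cite{Veech,Zorich}.
The kernel of the antisymmetric intersection matrix $\Omega$ of the permutation is an invariant field.
In the natural extension by zippered rectangles, $y(\omega)$ is the vector of heights, and its law is absolutely continuous in the image of $\Omega$.
By Proposition~\ref{prop:dual}, $W = \ker \Omega$.
The quotient is the absolute homology of the surface, and Theorem~\ref{thm:main} gives back the theorem of Avila and Viana~\cite{AV}.

\begin{thebibliography}{99}

\bibitem{AN} P. Arnoux, A. Nogueira, \emph{Mesures de Gauss pour des algorithmes de fractions continues multidimensionnelles}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).

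\bibitem{AV} A. Avila, M. Viana, \emph{Simplicity of Lyapunov spectra: proof of the Zorich-Kontsevich conjecture}, Acta Math. 198 (2007).

\bibitem{BF} U. Bader, A. Furman, \emph{Boundaries, rigidity of representations, and Lyapunov exponents}, Proceedings of the ICM, Seoul, 2014.

\bibitem{Benoist} Y. Benoist, \emph{Automorphismes des c\^ones convexes}, Invent. Math. 141 (2000).

\bibitem{BQ} Y. Benoist, J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{BG} A. Broise-Alamichel, Y. Guivarc'h, \emph{Exposants caract\'eristiques de l'algorithme de Jacobi-Perron et de la transformation associ\'ee}, Ann. Inst. Fourier 51 (2001).

\bibitem{EM} A. Eskin, C. Matheus, \emph{A coding-free simplicity criterion for the Lyapunov exponents of Teichm\"uller curves}, arXiv:1210.2157.

\bibitem{FS} C. Fougeron, A. Skripchenko, \emph{Simplicity of spectrum for certain multidimensional continued fraction algorithms}, arXiv:1904.13297.

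\bibitem{Furstenberg} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).

\bibitem{GLD} T. Garrity, J. Lehmann Duke, \emph{Ergodicity and algebraicity of the fast and slow triangle maps}, arXiv:2409.05822.

\bibitem{GM} I. Goldsheid, G. Margulis, \emph{Lyapunov indices of a product of random matrices}, Russian Math. Surveys 44 (1989).

\bibitem{GR} Y. Guivarc'h, A. Raugi, \emph{Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence}, Z. Wahrsch. Verw. Gebiete 69 (1985).

\bibitem{HT} A. Herrera Torres, \emph{Simplicity of the Lyapunov spectrum for multidimensional continued fraction algorithms}, PhD thesis, IMPA, 2009.

\bibitem{Lagarias} J. C. Lagarias, \emph{The quality of the Diophantine approximations found by the Jacobi-Perron algorithm and related algorithms}, Monatsh. Math. 115 (1993).

\bibitem{MMY} C. Matheus, M. M\"oller, J.-C. Yoccoz, \emph{A criterion for the simplicity of the Lyapunov spectrum of square-tiled surfaces}, Invent. Math. 202 (2015).

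\bibitem{Mercat} P. Mercat, \emph{Computation of invariant densities for continued fraction algorithms}, arXiv:2311.10046.

\bibitem{Onishchik} A. L. Onishchik, \emph{Topology of transitive transformation groups}, Johann Ambrosius Barth, 1994.

\bibitem{Schweiger} F. Schweiger, \emph{Multidimensional continued fractions}, Oxford University Press, 2000.

\bibitem{Selmer} E. S. Selmer, \emph{On the irreducibility of certain trinomials}, Math. Scand. 4 (1956).

\bibitem{Veech} W. A. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).

\bibitem{Zorich} A. Zorich, \emph{Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents}, Ann. Inst. Fourier 46 (1996).

\end{thebibliography}

\end{document}
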